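\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Generators of nonlinear semigroups in infinite dimensions]
{Generators of nonlinear semigroups in infinite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47H20; Secondary 46G20, 47H06, 32H50, 34G20}

\begin{abstract}
In this paper, we settle the problem of the existence of a generator
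for a strongly continuous nonlinear semigroup in a general Banach
space, both for holomorphic mappings and for nonexpansive mappings.
We prove that every such semigroup of holomorphic self-mappings of a
bounded domain has a densely defined generator. Density holds, more
generally, for semigroups which are locally uniformly of class
$C^{1,1}$. On a bounded convex domain we obtain a full Hille--Yosida
theorem: the generators are exactly the densely defined operators with
holomorphic resolvents, and the semigroup is given by the exponential
formula. No assumption is made on the geometry of the space, and the
semigroup need not be uniformly continuous. In the opposite direction,
we construct a nonexpansive semigroup on a separable Banach space
which is not generated by any accretive operator. Thus K\=omura's
theorem extends to all Banach spaces for holomorphic mappings, but not
for nonexpansive mappings.
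\end{abstract}

\keywords{Accretive operator, Hille--Yosida theorem, holomorphic
semigroup, infinitesimal generator, nonlinear resolvent}

\maketitle

\section{Introduction}\label{sec1}

A continuous one-parameter semigroup of holomorphic self-mappings of a
domain in $\mathbb{C}^n$ is always the flow of a holomorphic vector
field (see \cite{BP} for the disc, and \cite{Ab}). In infinite
dimensions this fails already for linear mappings. For example, let
$F_t(x)=(e^{-nt}x_n)_{n\geq 1}$ on the unit ball of $\ell^2$. The orbit
of $x$ is differentiable at $t=0$ only if $(nx_n)_{n\geq1}\in\ell^2$.
For linear contractions, the Hille--Yosida theorem provides the
substitute in every Banach space. The generator is densely defined, it
is characterized by its resolvents, and it determines the semigroup.

The nonlinear theory has two halves. Crandall and Liggett \cite{CL1}
proved that, in any Banach space, an accretive operator which satisfies
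a range condition generates a nonexpansive semigroup. The other half
consists in recovering a generator from a given semigroup. It was
obtained by K\=omura \cite{Ko} in Hilbert spaces (see also \cite{CP}),
and by Baillon \cite{Ba} in the following form. The terminology is
recalled in Section \ref{sec2}.

\begin{theorem}\label{t.Komura}
Every nonexpansive semigroup on a closed convex subset of a uniformly
smooth Banach space is generated by an accretive operator.
\end{theorem}

Reich \cite{Re} treated reflexive spaces with a uniformly G\^ateaux
differentiable norm. For general norms, Crandall and Liggett
\cite{CL1}, \cite{CL2} showed that a generator need not be unique, that
a generated semigroup may have no differentiable orbit, and that
K\=omura's approximation of the resolvent may diverge. These examples
do not decide the following problem (see \cite{Cr} for a survey of the
theory).

\begin{question}[K\=omura's problem in Banach spaces]\label{q.nonexp}
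Is every nonexpansive semigroup on a closed convex subset of a Banach
space generated by an accretive operator?
\end{question}

A parallel theory for holomorphic mappings was developed by Reich and
Shoikhet \cite{RS96}, \cite{RS98}, \cite{RS05}. It contains the
following result.

\begin{theorem}\label{t.RS}
Let $\Omega$ be a bounded convex domain in a complex Banach space $X$.

$(i)$ If $\{F_t\}$ is a holomorphic semigroup on $\Omega$ such that
$F_t$ tends to the identity, as $t\to0^+$, uniformly on each set
strictly inside $\Omega$, then its generator is a holomorphic mapping
defined on all of $\Omega$.

$(ii)$ A bounded holomorphic mapping $A:\Omega\to X$ generates a
holomorphic semigroup on $\Omega$ if and only if it has holomorphic
resolvents.
\end{theorem}

In the linear case, Theorem \ref{t.RS} concerns bounded generators
only. Semigroups which are merely strongly continuous have been
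described in special situations, notably for holomorphic isometries of
the Hilbert ball and related domains (Vesentini \cite{Ve}, Stach\'o
\cite{St}) and for groups of analytic mappings near a common fixed
point (Flato, Pinczon and Simon \cite{FPS}). For semigroups of smooth
mappings with partially defined generators, see Chernoff and Marsden
\cite{CM}. The holomorphic form of K\=omura's problem is as follows.

\begin{question}\label{q.hol}
Let $\{F_t\}$ be a strongly continuous holomorphic semigroup on a
bounded domain $\Omega$ in a complex Banach space. Is its generator
densely defined? If $\Omega$ is convex, are the generators
characterized by their resolvents, and does the exponential formula
hold?
\end{question}

To our knowledge, both questions have remained open.

Recently, Graham, Hamada, Kohr and Kohr \cite{GHKK} solved the Loewner
PDE on the unit ball of a separable reflexive complex Banach space.
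Their starting point (\cite[Proposition 3.1]{GHKK}; cf. \cite{HK}) is to
regard the difference between the identity and a transition mapping as
a generator in its own right. An estimate for one short time step is
carried to long time intervals by the semigroup property and the Cauchy
estimates, and Vitali's theorem is used to obtain differentiability in
time on the whole ball. Their estimate involves the norm of the linear
part of the vector field, which is assumed to be bounded.

In this paper, we likewise consider the vector fields
$A_h=(I-F_h)/h$. These admit no bound which is uniform in $h$, so we
work with their resolvents, which were already the tool in
\cite{Ko}. The new point is that the semigroup property turns the
equation $x+\lambda A_h(x)=y$ into a fixed point equation whose
contraction constant does not depend on $h$. A second order bound for
the mappings replaces the smoothness of the norm.

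We prove that every semigroup which is locally uniformly of class
$C^{1,1}$, on an open subset of a real or complex Banach space, has a
densely defined generator (Theorem \ref{t.local}). We deduce that a
holomorphic semigroup on any bounded domain is determined by its
generator (Theorem \ref{t.bounded}). On a bounded convex domain, we
prove that the generators are exactly the densely defined operators
with holomorphic resolvents, and we obtain the exponential formula
(Theorems \ref{t.resolvent} and \ref{t.generation}). These results give
a positive answer to Question \ref{q.hol} in every complex Banach
space. Finally, we give a negative answer to Question \ref{q.nonexp},
by means of a semigroup which is defined on the whole of a separable
space of continuous functions (Theorem \ref{t.example}).

\section{Preliminaries}\label{sec2}

Let $X$ be a real or complex Banach space. We write $\B(a,r)$ and
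$\overline{\B}(a,r)$ for the open and the closed ball with center $a$
and radius $r$, $I$ for the identity mapping, and $DF(x)$ for the
Fr\'echet derivative of $F$ at $x$. A subset $E$ of a bounded domain
$\Omega$ lies strictly inside $\Omega$ if $\dist(E,\partial\Omega)>0$.

\begin{definition}\label{d.semigroup}
A semigroup on a set $\Omega\subset X$ is a family of mappings
$F_t:\Omega\to\Omega$, $t\geq0$, such that $F_0=I$,
$F_{t+s}=F_t\circ F_s$, and $F_t(x)\to x$ as $t\to0^+$ for each
$x\in\Omega$. It is called holomorphic, or nonexpansive, if every $F_t$
is so. Its generator is the mapping
\[
A(x)=\lim_{h\to0^+}\frac{x-F_h(x)}{h},
\]
defined on the set $\dom A$ of those $x\in\Omega$ for which the limit
exists in norm.
\end{definition}

\begin{definition}\label{d.smooth}
A semigroup on an open set $\Omega$ is locally uniformly of class
$C^{1,1}$ if for each $a\in\Omega$ there are $R,T>0$ and $K\geq1$ such
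that $\B(a,R)\subset\Omega$, the mappings $F_t$, $0\leq t\leq T$, are
differentiable on $\B(a,R)$, and
\begin{equation}\label{e.smooth}
\|DF_t(x)\|\leq K,\qquad \|DF_t(x)-DF_t(x')\|\leq K\|x-x'\|
\end{equation}
for $x,x'\in\B(a,R)$ and $0\leq t\leq T$.
\end{definition}

By the Cauchy estimates, every holomorphic semigroup on a bounded
domain has this property, with $R$ and $K$ independent of $T$. From
(\ref{e.smooth}) we get
\begin{equation}\label{e.Taylor}
\|F_t(x')-F_t(x)-DF_t(x)(x'-x)\|\leq\frac K2\|x'-x\|^2
\end{equation}
for the same $x$, $x'$ and $t$.

\begin{lemma}\label{l.continuity}
In the situation of Definition $\ref{d.smooth}$, the mappings
$t\mapsto F_t(x)$ and $t\mapsto DF_t(x)v$ are continuous on $[0,T]$ for
all $x\in\B(a,R)$ and $v\in X$.
\end{lemma}

\begin{proof}
For small $h>0$ we have $F_h(x)\in\B(a,R)$, and hence
$\|F_{t+h}(x)-F_t(x)\|\leq K\|F_h(x)-x\|$ for all $t\in[0,T]$. This
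proves the first assertion. By (\ref{e.Taylor}), the second mapping is
the uniform limit of the continuous mappings
$t\mapsto(F_t(x+\varepsilon v)-F_t(x))/\varepsilon$ as
$\varepsilon\to0$.
\end{proof}

Now let $\Omega$ be a bounded convex domain in a complex Banach space.
Let $\varrho$ be the integrated form of the infinitesimal
Carath\'eodory metric $\sup_u|Du(x)v|$, where $u$ runs over the
holomorphic functions on $\Omega$ with $|u|<1$. The following
properties are classical (see \cite{FV}, \cite{Ha}). The last one is
due to Earle and Hamilton \cite{EH}.

\begin{lemma}\label{l.metric}
\begin{enumerate}
\item[(i)] Holomorphic self-mappings of $\Omega$ do not increase
$\varrho$.
\item[(ii)] We have $\|x-z\|\leq(\diam\Omega)\varrho(x,z)$ on $\Omega$.
If $E$ lies strictly inside $\Omega$, then
$\varrho(x,z)\leq\|x-z\|/\dist(E,\partial\Omega)$ for $x,z\in E$.
\item[(iii)] Every $\varrho$-bounded set lies strictly inside $\Omega$,
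and $(\Omega,\varrho)$ is complete.
\item[(iv)] A holomorphic self-mapping of $\Omega$ whose image lies
strictly inside $\Omega$ is a strict contraction for $\varrho$.
\end{enumerate}
\end{lemma}

We use Vitali's theorem in the following form.

\begin{lemma}\label{l.Vitali}
Let $G_n$ be holomorphic self-mappings of $\Omega$ such that $G_n(x)$
converges to a point of $\Omega$ for every $x$ in a nonempty open set
$U\subset\Omega$. Then $G_n$ converges pointwise on $\Omega$ to a
holomorphic self-mapping $G$ of $\Omega$, and $DG_n(x)v\to DG(x)v$ for
all $x\in\Omega$, $v\in X$.
\end{lemma}

\begin{proof}
Complex lines meet $\Omega$ in convex sets. The vector valued Vitali
theorem \cite[Theorem 2.1]{AN}, applied on the lines which meet $U$,
gives pointwise convergence on $\Omega$. Applied again, it gives locally
uniform convergence on every complex line. Thus the derivatives
converge as stated, and the limit is bounded and holomorphic on complex
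lines, hence holomorphic. For $x_0\in U$ we have
$\varrho(G_n(x),G_n(x_0))\leq\varrho(x,x_0)$. So $\{G_n(x)\}$ is
$\varrho$-bounded, and $G(x)\in\Omega$ by Lemma \ref{l.metric} (iii).
\end{proof}

An operator is a subset $B$ of $X\times X$, and $\dom B$ is its
projection on the first factor. Mappings are identified with their
graphs.

\begin{definition}\label{d.resolvent}
An operator $B\subset\Omega\times X$ has holomorphic resolvents if, for
all $\lambda>0$ and $y\in\Omega$, there is exactly one point
$x=J_\lambda(y)$ such that $(x,(y-x)/\lambda)\in B$, and each
$J_\lambda:\Omega\to\Omega$ is holomorphic.
\end{definition}

Finally, we recall the notions which occur in Question \ref{q.nonexp}
(see \cite{Bar}, \cite{Cr}). An operator $B$ is accretive if
$\|x-x'\|\leq\|x-x'+\lambda(v-v')\|$ for all $(x,v),(x',v')\in B$ and
$\lambda>0$. A continuous mapping $u:[0,T]\to X$ is a mild solution of
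$u'+Bu\ni0$ if for every $\varepsilon>0$ there are times
$0=t_0<\dots<t_k$ with $T-\varepsilon<t_k\leq T$ and
$t_j-t_{j-1}\leq\varepsilon$, a point $u_0$ with
$\|u_0-u(0)\|\leq\varepsilon$, and pairs $(u_j,w_j)\in B$,
$1\leq j\leq k$, such that
\[
\sum_{j=1}^k\|u_j-u_{j-1}+(t_j-t_{j-1})w_j\|\leq\varepsilon,\qquad
\|u_j-u(t)\|\leq\varepsilon\quad(t_{j-1}<t\leq t_j).
\]

\begin{definition}\label{d.generated}
A semigroup is generated by the operator $B$ if each of its orbits is a
mild solution of $u'+Bu\ni0$ on every interval $[0,T]$.
\end{definition}

No range condition is required here. In particular, the semigroups
given by the Crandall--Liggett theorem are generated in this sense. Put
\[
[p,w]=\lim_{\varepsilon\to0^+}
\frac{\|p+\varepsilon w\|-\|p\|}{\varepsilon}
=\inf_{\varepsilon>0}\frac{\|p+\varepsilon w\|-\|p\|}{\varepsilon}.
\]
Being an infimum of continuous functions, $[p,w]$ is upper
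semicontinuous. The next result is due to B\'enilan \cite{Be} (see also
\cite[Chapter 4]{Bar}).

\begin{lemma}\label{l.Benilan}
Let $\omega\geq0$, let $B+\omega I$ be accretive, and let $u$ be a mild
solution of $u'+Bu\ni0$ on $[0,T]$. Then, for all $(x,v)\in B$ and
$t\in[0,T]$,
\begin{equation}\label{e.Benilan}
\|u(t)-x\|\leq\|u(0)-x\|
+\int_0^t\big([u(\tau)-x,-v]+\omega\|u(\tau)-x\|\big)\,d\tau.
\end{equation}
\end{lemma}

\section{Generators of smooth semigroups on an open subset of a Banach
space}\label{sec3}

In this section, $X$ is any real or complex Banach space, and $\{F_t\}$
is a semigroup on an open set $\Omega\subset X$ which is locally
uniformly of class $C^{1,1}$. We denote its generator by $A$, and we put
$A_h=(I-F_h)/h$. We first show that the graph of $A$ contains all limits
of points of the graphs of $A_h$.

\begin{proposition}\label{p.closed}
Let $h_n\to0^+$, $x_n\to x\in\Omega$ and $A_{h_n}(x_n)\to v$. Let $T$ be
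as in Definition $\ref{d.smooth}$ for $a=x$. Then
\begin{equation}\label{e.integral}
F_t(x)=x-\int_0^tDF_s(x)v\,ds,\qquad 0\leq t\leq T.
\end{equation}
In particular, $x\in\dom A$ and $A(x)=v$.
\end{proposition}

\begin{proof}
Write $h=h_n$ and $v_n=A_h(x_n)$, so that $F_h(x_n)=x_n-hv_n$. By the
semigroup property, (\ref{e.smooth}) and (\ref{e.Taylor}),
\[
F_{(k+1)h}(x_n)-F_{kh}(x_n)=F_{kh}(x_n-hv_n)-F_{kh}(x_n)
=-hDF_{kh}(x)v+o(h)
\]
as $n\to\infty$, uniformly for $0\leq kh\leq T$. We sum over
$0\leq k<\lfloor t/h\rfloor$. By (\ref{e.smooth}) and Lemma
\ref{l.continuity}, the sum of the left sides tends to $F_t(x)-x$, and
the sum of the right sides tends to $-\int_0^tDF_s(x)v\,ds$. The
integrand is continuous and equals $v$ at $s=0$, which gives the last
assertion.
\end{proof}

The following theorem is the main step of the paper.

\begin{theorem}\label{t.local}
For all $a\in\Omega$ and $\varepsilon>0$, there exist
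$\delta,\lambda_0>0$ such that the following statements hold whenever
$y\in\B(a,\delta)$ and $0<\lambda\leq\lambda_0$.
\begin{enumerate}
\item[(i)] For $0<h\leq\lambda$, the equation $x+\lambda A_h(x)=y$ has
a solution $x_h\in\Omega$ with $\|x_h-y\|\leq\varepsilon$.
\item[(ii)] These solutions can be chosen so that they converge, as
$h\to0^+$, to a point $x^*\in\dom A$ with $x^*+\lambda A(x^*)=y$.
\end{enumerate}
In particular, $\dom A$ is dense in $\Omega$.
\end{theorem}

\begin{proof}
Let $R,T,K$ be as in Definition \ref{d.smooth}. Choose
$r\in(0,\varepsilon]$ and $N\geq1$ such that, with $\rho=2Kr$,
\[
\rho\leq\frac R2,\qquad K^2\rho\leq\frac18,\qquad Ke^{-N}\leq\frac14.
\]
Since $\|F_t(y)-y\|\leq(K+1)\|y-a\|+\|F_t(a)-a\|$, there are
$\delta\in(0,R/2)$ and $\tau\in(0,T]$ such that
\begin{equation}\label{e.small}
\|F_t(y)-y\|\leq\frac r4,\qquad y\in\B(a,\delta),\quad 0\leq t\leq\tau.
\end{equation}
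Let $\lambda_0=\tau/(2N+1)$. Fix $y\in\B(a,\delta)$ and
$0<h\leq\lambda\leq\lambda_0$, and put
\[
\theta=\frac{h}{\lambda+h},\qquad q=1-\theta,\qquad
m=\lceil N/\theta\rceil.
\]
Then $q\geq1/2$, $Kq^m\leq1/4$, and $mh\leq N(\lambda+h)+h\leq\tau$. The
balls $V=\overline{\B}(y,r)$ and $W=\overline{\B}(y,\rho)$ are
contained in $\B(a,R)$, and $F_h(V)\subset W$ by (\ref{e.smooth}) and
(\ref{e.small}). The equation in (i) reads
\[
x=\Theta(x),\qquad\mbox{where}\quad\Theta(x)=\theta y+qF_h(x).
\]

We measure the failure of $F_t$ to be affine by the mappings
\[
g_t(z)=F_t(\theta y+qz)-qF_t(z),\qquad z\in W,\quad 0\leq t\leq\tau.
\]
We have $g_t(y)=\theta F_t(y)$ and
$Dg_t(z)=q\,(DF_t(\theta y+qz)-DF_t(z))$. Hence (\ref{e.smooth}) gives
\begin{equation}\label{e.g}
\|g_t(z)-g_t(z')\|\leq qK\theta\rho\,\|z-z'\|,\qquad z,z'\in W.
\end{equation}
By the semigroup property,
\begin{equation}\label{e.step}
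F_{jh}(\Theta(x))=qF_{(j+1)h}(x)+g_{jh}(F_h(x)),\qquad
x\in V,\quad 0\leq j<m.
\end{equation}

(i) Let $u_0=y$ and $u_{n+1}=\Theta(u_n)$. Suppose that
$u_0,\dots,u_{n-1}\in V$. Using (\ref{e.step}) successively for
$j=0,\dots,l-1$, we obtain
\begin{equation}\label{e.long}
u_n=q^lF_{lh}(u_{n-l})+\sum_{j=0}^{l-1}q^jg_{jh}(F_h(u_{n-1-j})),
\qquad 1\leq l\leq\min\{n,m\}.
\end{equation}
Take $l=\min\{n,m\}$ and compare $u_n$ with the point
\[
q^lF_{lh}(y)+\sum_{j=0}^{l-1}\theta q^jF_{jh}(y).
\]
This point is a convex combination of points $F_t(y)$ with $t\leq\tau$,
so its distance from $y$ is at most $r/4$. The first terms of the two
expressions coincide if $l=n$, and they differ by at most
$Kq^mr\leq r/4$ if $l=m$. By (\ref{e.g}), the two sums differ by at most
$K\rho^2=2K^2\rho r\leq r/4$. Thus $u_n\in V$. By induction, all the
points $u_n$ are defined and belong to $V$.

Let $e_n=\|u_{n+1}-u_n\|$. For $n\geq m$, we subtract the identities
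(\ref{e.long}) for $n$ and $n+1$, both with $l=m$, and we find that
\[
e_n\leq Kq^me_{n-m}+K^2\rho\sum_{j=0}^{m-1}\theta q^je_{n-1-j}
\leq\frac38\max_{n-m\leq k<n}e_k.
\]
Therefore $e_n$ decreases to zero at a geometric rate, and $u_n$
converges to a fixed point $x_h\in V$ of $\Theta$. This proves (i).

(ii) For $x\in V$, the point $y+(x-y)/q$ belongs to $W$. So we may define
\[
\Psi_h(x)=q^mF_{mh}(x)
+\sum_{j=0}^{m-1}q^jg_{jh}\Big(y+\frac{x-y}{q}\Big),\qquad x\in V.
\]
Since $F_h(x_h)=y+(x_h-y)/q$, letting $n\to\infty$ in (\ref{e.long})
shows that $\Psi_h(x_h)=x_h$. By (\ref{e.smooth}), (\ref{e.small}) and
(\ref{e.g}),
\begin{equation}\label{e.contraction}
\|\Psi_h(x)-\Psi_h(x')\|\leq\frac38\|x-x'\|\quad(x,x'\in V),\qquad
\|\Psi_h(y)-y\|\leq\frac r4.
\end{equation}
The constants in (\ref{e.contraction}) do not depend on $h$.

We now let $h\to0^+$, with $y$ and $\lambda$ fixed. By
(\ref{e.Taylor}),
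\begin{align*}
g_t\Big(y+\frac{x-y}{q}\Big)
&=F_t(x)-qF_t\Big(x+\frac\theta q(x-y)\Big)\\
&=\theta\big(F_t(x)+DF_t(x)(y-x)\big)+E_t,
\end{align*}
where $\|E_t\|\leq K\theta^2r^2$. The terms $E_t$ contribute at most
$K\theta r^2$ to $\Psi_h(x)$. Moreover, $mh\to N\lambda$,
$\theta/h\to1/\lambda$, and $q^j-e^{-jh/\lambda}\to0$ uniformly for
$0\leq j\leq m$. In view of Lemma \ref{l.continuity}, $\Psi_h$ converges
pointwise on $V$ to
\[
\Psi(x)=e^{-N}F_{N\lambda}(x)+\frac1\lambda\int_0^{N\lambda}
e^{-t/\lambda}\big(F_t(x)+DF_t(x)(y-x)\big)\,dt.
\]
The mapping $\Psi$ inherits (\ref{e.contraction}). Hence it is a strict
contraction of $V$ into itself, and it has a fixed point $x^*\in V$. From
\[
\|x_h-x^*\|=\|\Psi_h(x_h)-\Psi(x^*)\|
\leq\frac38\|x_h-x^*\|+\|\Psi_h(x^*)-\Psi(x^*)\|,
\]
we conclude that $x_h\to x^*$. Consequently
$A_h(x_h)=(y-x_h)/\lambda\to(y-x^*)/\lambda$, and (ii) follows from
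Proposition \ref{p.closed}.

Taking $y=a$, we obtain a point of $\dom A$ within distance
$\varepsilon$ of $a$. This completes the proof.
\end{proof}

\begin{remark}
If the mappings $F_t$ are linear, then $F_t(x)+DF_t(x)(y-x)=F_t(y)$, and
the equation $x=\Psi(x)$ is a truncated form of the classical expression
of the resolvent as a Laplace transform.
\end{remark}

The next result answers the first part of Question \ref{q.hol}.

\begin{theorem}\label{t.bounded}
Let $\{F_t\}$ be a holomorphic semigroup on a bounded domain $\Omega$ in
a complex Banach space, and let $A$ be its generator. Then $\dom A$ is
dense in $\Omega$ and invariant under every $F_t$. For $x\in\dom A$, the
orbit of $x$ is of class $C^1$ on $[0,\infty)$, and
\begin{equation}\label{e.PDE}
\frac{\partial}{\partial t}F_t(x)=-A(F_t(x))=-DF_t(x)A(x),\qquad t\geq0.
\end{equation}
No other holomorphic semigroup on $\Omega$ has the generator $A$.
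\end{theorem}

\begin{proof}
Density follows from Theorem \ref{t.local}. Let $x\in\dom A$. Since $T$
is now arbitrary, Proposition \ref{p.closed} with $x_n=x$ gives
(\ref{e.integral}) for all $t\geq0$, where $v=A(x)$. Thus the orbit is of
class $C^1$. Its right derivative at $t$ is $-A(F_t(x))$ by definition,
which proves the invariance and (\ref{e.PDE}).

Let $\{G_t\}$ be a holomorphic semigroup with the same generator. Fix
$x\in\dom A$ and $t>0$, and let $\varphi(s)=F_{t-s}(G_s(x))$,
$0\leq s\leq t$. This mapping is continuous by (\ref{e.smooth}) and Lemma
\ref{l.continuity}. For $s<t$ and $z=G_s(x)\in\dom A$, we have
\[
\varphi(s+h)-\varphi(s)=F_{t-s-h}(G_h(z))-F_{t-s-h}(F_h(z))=o(h),
\qquad h\to0^+,
\]
because $G_h(z)-F_h(z)=o(h)$. Hence $\varphi$ is constant, and
$F_t(x)=G_t(x)$. By density, $F_t=G_t$.
\end{proof}

\section{The Hille--Yosida theorem on a bounded convex domain in a
complex Banach space}\label{sec4}

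In this section, $\Omega$ is a bounded convex domain in a complex Banach
space $X$. We first pass from the local resolvents of Theorem
\ref{t.local} to resolvents defined for all $y\in\Omega$ and all
$\lambda>0$.

\begin{theorem}\label{t.resolvent}
Let $\{F_t\}$ be a holomorphic semigroup on $\Omega$ with generator $A$.
Then $A$ is densely defined and has holomorphic resolvents $J_\lambda$.
Moreover,
\begin{equation}\label{e.exponential}
F_t(x)=\lim_{n\to\infty}(J_{t/n})^n(x),\qquad x\in\Omega,\quad t>0.
\end{equation}
\end{theorem}

\begin{proof}
Let $\lambda,h>0$, $\theta=h/(\lambda+h)$ and $y\in\Omega$. By
convexity, the image of the mapping
$x\mapsto\theta y+(1-\theta)F_h(x)$ lies strictly inside $\Omega$. By
Lemma \ref{l.metric}, this mapping has a unique fixed point
$J_{\lambda,h}(y)$, which is the limit of the iterates starting at $y$.
These iterates are holomorphic in $y$. By Lemma \ref{l.Vitali},
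$J_{\lambda,h}$ is a holomorphic self-mapping of $\Omega$. The point
$J_{\lambda,h}(y)$ is the only solution of $x+\lambda A_h(x)=y$ in
$\Omega$.

By Theorem \ref{t.local}, there are a ball $U\subset\Omega$ and
$\lambda_0>0$ such that, for $y\in U$ and $\lambda\leq\lambda_0$, the
points $J_{\lambda,h}(y)$ converge in $\Omega$ as $h\to0^+$. Lemma
\ref{l.Vitali} shows that, for $\lambda\leq\lambda_0$, the mappings
$J_{\lambda,h}$ converge pointwise on $\Omega$ to a holomorphic
self-mapping $J_\lambda$.

Next, let $\lambda>\lambda_0$ and $y\in\Omega$. Put
$\alpha=\lambda_0/\lambda$ and $L(x)=\alpha y+(1-\alpha)x$. By Lemma
\ref{l.metric} (iv), $L$ is a contraction for $\varrho$ with some
constant $\kappa<1$. If $x=J_{\lambda,h}(y)$, then
$x+\lambda_0A_h(x)=L(x)$, so $x$ is a fixed point of
$J_{\lambda_0,h}\circ L$. Let $x^*$ be the fixed point of the strict
contraction $J_{\lambda_0}\circ L$. Then
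\[
(1-\kappa)\,\varrho(J_{\lambda,h}(y),x^*)
\leq\varrho\big(J_{\lambda_0,h}(L(x^*)),J_{\lambda_0}(L(x^*))\big)\to0.
\]
Hence, for every $\lambda>0$, the limit
$J_\lambda=\lim_{h\to0^+}J_{\lambda,h}$ exists and is a holomorphic
self-mapping of $\Omega$.

By Proposition \ref{p.closed}, the point $x=J_\lambda(y)$ belongs to
$\dom A$ and satisfies $x+\lambda A(x)=y$. Conversely, let $x$ be any
solution of this equation. Then $y_h=x+\lambda A_h(x)$ tends to $y$. For
small $h$ we have $y_h\in\Omega$ and $x=J_{\lambda,h}(y_h)$, and so
$\varrho(x,J_{\lambda,h}(y))\leq\varrho(y_h,y)\to0$. Thus
$x=J_\lambda(y)$, and $A$ has holomorphic resolvents.

It remains to prove (\ref{e.exponential}). By density and Lemma
\ref{l.metric} (i), we may assume that $x\in\dom A$. Let $u(s)=F_s(x)$,
and let $\eta$ be the modulus of continuity of $u'$ on $[0,t]$. For
$\lambda=t/n$ and $1\leq k\leq n$, put
$y_k=u(k\lambda)-\lambda u'(k\lambda)$. Then
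\[
\|y_k-u((k-1)\lambda)\|\leq\lambda\eta(\lambda).
\]
The set $u([0,t])$ is compact. So, for large $n$, all the points $y_k$
lie in a fixed set strictly inside $\Omega$, and
$u(k\lambda)=J_\lambda(y_k)$ by (\ref{e.PDE}). Lemma \ref{l.metric} gives
\[
\varrho\big(u(k\lambda),J_\lambda^k(x)\big)
\leq\varrho\big(u((k-1)\lambda),J_\lambda^{k-1}(x)\big)
+C\lambda\eta(\lambda),
\]
where $C$ does not depend on $k$ or $n$. Summing, we obtain
$\varrho(u(t),J_{t/n}^n(x))\leq Ct\eta(t/n)\to0$.
\end{proof}

We now prove the converse. The convergence argument is the double
induction of Crandall and Liggett \cite{CL1}, carried out for an
invariant metric which is convex up to an error of second order.

\begin{theorem}\label{t.generation}
Let $B\subset\Omega\times X$ be an operator with holomorphic resolvents
such that $\dom B$ is dense in $\Omega$. Then $B$ is the generator of a
unique holomorphic semigroup on $\Omega$. In particular, $B$ is single
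valued.
\end{theorem}

\begin{proof}
Fix $(x,v)\in B$ and $T>0$. Below, $\lambda$ is small, and the constants
depend only on $x$, $v$, $T$ and $\Omega$. Since
$x=J_\lambda(x+\lambda v)$, Lemma \ref{l.metric} gives
\begin{equation}\label{e.increments}
\varrho\big(J_\lambda^k(x),J_\lambda^{k-1}(x)\big)
\leq\varrho(x,x+\lambda v)\leq C_0\lambda,\qquad k\geq1.
\end{equation}
Hence the points $J_\lambda^k(x)$ with $k\lambda\leq T$ lie in a fixed
convex set $E$ strictly inside $\Omega$.

Let $d(z,w)=\sup|u(z)-u(w)|$, the supremum being taken over all
holomorphic functions $u$ on $\Omega$ with $|u|<1$. Holomorphic
self-mappings do not increase $d$, and
$\|z-w\|/\diam\Omega\leq d(z,w)\leq\varrho(z,w)$. The second derivatives
of the functions $u$ are uniformly bounded on $E$. Therefore
\begin{equation}\label{e.convex}
d(\alpha z+\beta w,p)\leq\alpha d(z,p)+\beta d(w,p)+C_1\alpha\|z-w\|^2
\end{equation}
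for $z,w\in E$, $p\in\Omega$, and $\alpha,\beta\geq0$ with
$\alpha+\beta=1$.

Let $0<\mu\leq\lambda$, $\alpha=\mu/\lambda$, $\beta=1-\alpha$,
$z_k=J_\lambda^k(x)$ and $a_{k,n}=d(z_k,J_\mu^n(x))$. Since
$(z_k,(z_{k-1}-z_k)/\lambda)\in B$, we have
$z_k=J_\mu(\alpha z_{k-1}+\beta z_k)$. From (\ref{e.increments}) and
(\ref{e.convex}) we obtain $a_{k,0}\leq C_0k\lambda$,
$a_{0,n}\leq C_0n\mu$, and
\[
a_{k,n}\leq\alpha a_{k-1,n-1}+\beta a_{k,n-1}+C_2\mu\lambda,
\qquad k,n\geq1,\quad k\lambda\leq T.
\]
We also have
\[
\alpha\big((k-1)\lambda-(n-1)\mu\big)^2
+\beta\big(k\lambda-(n-1)\mu\big)^2
=(k\lambda-n\mu)^2+\alpha\beta\lambda^2,
\]
and $\alpha\beta\lambda^2\leq\mu\lambda$. Induction on $n$ and the
concavity of the square root now give
\[
a_{k,n}\leq C_0\big((k\lambda-n\mu)^2+n\mu\lambda\big)^{1/2}
+C_2n\mu\lambda,\qquad k\lambda\leq T.
\]

As $T$ is arbitrary, it follows that for each $t\geq0$ the limit
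\[
F_t(x)=\lim_{\lambda\to0^+,\ k\lambda\to t}J_\lambda^k(x)
\]
exists in $(\Omega,\varrho)$ for $x\in\dom B$. By density and Lemma
\ref{l.metric}, it exists for all $x\in\Omega$. The mappings $F_t$ are
holomorphic by Lemma \ref{l.Vitali}. The identity
$J_\lambda^{k+l}=J_\lambda^k\circ J_\lambda^l$ and Lemma \ref{l.metric}
(i) give $F_{t+s}=F_t\circ F_s$. By (\ref{e.increments}), $F_t(x)\to x$
as $t\to0^+$ for $x\in\dom B$, and hence for all $x\in\Omega$. Thus
$\{F_t\}$ is a holomorphic semigroup. Let $A$ be its generator.

For $(x,v)\in B$, the Cauchy estimates give, uniformly in $k\geq1$,
\[
J_\lambda^k(x)-J_\lambda^{k-1}(x)
=J_\lambda^k(x)-J_\lambda^k(x+\lambda v)
=-\lambda DJ_\lambda^k(x)v+O(\lambda^2).
\]
We sum over $1\leq k\leq\lfloor t/\lambda\rfloor$ and let
$\lambda\to0^+$. By Lemma \ref{l.Vitali} and bounded convergence, we
obtain $F_t(x)=x-\int_0^tDF_s(x)v\,ds$. Hence $x\in\dom A$ and $A(x)=v$,
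that is, $B\subset A$.

Conversely, let $x\in\dom A$, and choose $\lambda>0$ such that
$y=x+\lambda A(x)$ belongs to $\Omega$. Since $B\subset A$, the point
$x'=J_\lambda(y)$ also satisfies $x'+\lambda A(x')=y$. By Theorem
\ref{t.resolvent}, $x'=x$, and so $(x,A(x))\in B$. Thus $A=B$. The
uniqueness of the semigroup was proved in Theorem \ref{t.bounded}.
\end{proof}

\begin{remark}
Theorems \ref{t.resolvent} and \ref{t.generation} give a bijection
between the holomorphic semigroups on $\Omega$ and the densely defined
operators with holomorphic resolvents. This completes the answer to
Question \ref{q.hol}. For linear contractions, restricted to the unit
ball, it is the correspondence of the Hille--Yosida theorem.
\end{remark}

\section{A nonexpansive semigroup without a generator on a separable
Banach space}\label{sec5}

In this section, the scalars are real and $\R^2$ carries the maximum
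norm. Our construction starts from the planar example of Crandall and
Liggett (see \cite{CL1}, \cite{CL2}), in which different accretive
operators generate the same semigroup. We approximate that semigroup by
flows which alternate between two of its generators. We then assemble
the flows in a space of convergent sequences, a device used by
Kisy\'nski \cite{Ki} in the linear theory, and we add a connected
parameter.

Let $\phi(s)=\max\{-1,\min\{1,s\}\}$. Put $\psi_n=\phi$ for odd $n$, and
$\psi_n=\phi^3$ (the cube of $\phi$) for even $n$. Consider the Lipschitz
vector fields
\[
V_n(a,b)=\big(\phi(n(a-b)),\,-\psi_n(n(a-b))\big),\qquad
(a,b)\in\R^2,\quad n\in\N,
\]
and let $\Phi^n_t$ be the flow of $z'=-V_n(z)$. Also, let
\[
\Phi^\infty_t(a,b)=(a-\sigma,b+\sigma),\qquad
\sigma=\operatorname{sgn}(a-b)\min\{t,|a-b|/2\}.
\]
Under $\Phi^\infty_t$, the two coordinates approach each other with unit
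speed and stop when they meet. Let $\overline{\N}=\N\cup\{\infty\}$ be
the one-point compactification of $\N$.

\begin{lemma}\label{l.planar}
For $n\in\overline{\N}$, the family $\{\Phi^n_t\}$ is a nonexpansive
semigroup on $\R^2$ with $\|\Phi^n_t(z)-z\|\leq t$. For $n\in\N$, we
have $\|\Phi^n_t(z)-\Phi^\infty_t(z)\|\leq1/n$ for all $z$ and $t\geq0$.
\end{lemma}

\begin{proof}
Let $n\in\N$, and let $(p_1,p_2)$ be the difference of two solutions of
$z'=-V_n(z)$. Since $\phi$ and $\psi_n$ are nondecreasing, we have
$p_1'\leq0\leq p_2'$ when $p_1\geq p_2$, and $p_2'\leq0\leq p_1'$ when
$p_2\geq p_1$. Hence $\max\{p_1,p_2\}$ is nonincreasing and
$\min\{p_1,p_2\}$ is nondecreasing. So $\Phi^n_t$ is nonexpansive. The
bound for the displacement holds because $\|V_n\|\leq1$.

The points of the diagonal are stationary for $\Phi^n$ and
$\Phi^\infty$. Off the diagonal, the two coordinates move towards each
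other and do not cross. The two orbits of $z$ agree up to the first time
at which their coordinates differ by at most $1/n$. From that time on,
both coordinates of both orbits stay in one interval of length at most
$1/n$. This proves the last estimate. The assertions about
$\Phi^\infty$ follow by letting $n\to\infty$.
\end{proof}

Let $M=\overline{\N}\times[-1,1]$, and let $X$ be the space of continuous
mappings $x=(x_1,x_2):M\to\R^2$ such that $x(n,\pm1)=0$ for all $n$,
with the supremum norm. This is a separable Banach space, isometric to
$C_0(\overline{\N}\times(-1,1)\times\{1,2\})$. Put $w(s)=1-s^2$ and
$c(s)=(s,0)$, and define
\begin{equation}\label{e.example}
(S_tx)(n,s)=\Phi^n_{w(s)t}\big(x(n,s)+c(s)\big)-c(s),\qquad
x\in X,\quad (n,s)\in M.
\end{equation}

The following theorem gives a negative answer to Question
\ref{q.nonexp}.

\begin{theorem}\label{t.example}
Formula $(\ref{e.example})$ defines a nonexpansive semigroup on $X$ such
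that $\|S_tx-x\|\leq t$ for all $x\in X$ and $t\geq0$. There is no pair
$(x,v)\in X\times X$ and no $\omega\geq0$ such that $(\ref{e.Benilan})$
holds for all orbits $u(t)=S_tz$, $z\in X$. Consequently, $\{S_t\}$ is
not generated by any accretive operator, nor by any operator $B$ such
that $B+\omega I$ is accretive for some $\omega\geq0$.
\end{theorem}

\begin{proof}
By Lemma \ref{l.planar}, the mapping $(n,t,z)\mapsto\Phi^n_t(z)$ is
continuous on $\overline{\N}\times[0,\infty)\times\R^2$. Since
$w(\pm1)=0$, it follows that $S_tx\in X$. The semigroup property,
nonexpansiveness and the bound for the displacement hold at each point
of $M$, by the same lemma.

Suppose that (\ref{e.Benilan}) holds for some $x$, $v$, $\omega$ and all
orbits. We first show that
\begin{equation}\label{e.forced}
v(n,s)=w(s)V_n\big(x(n,s)+c(s)\big),\qquad n\in\N,\quad |s|<1.
\end{equation}
Fix such a point $\xi=(n,s)$, an index $i\in\{1,2\}$ and a sign
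$\varepsilon=\pm1$. Choose a continuous function $\chi:M\to[0,1]$ which
vanishes on $\overline{\N}\times\{\pm1\}$ and takes the value $1$ exactly
at $\xi$. Let $p\in X$ have $i$-th component $\varepsilon\chi$ and other
component $0$. The norm of $p$ is attained only by the $i$-th component
at $\xi$. Since $M$ is compact, this implies that
\[
[\delta p,-v]=-\varepsilon v_i(\xi),\qquad\delta>0.
\]
Let $z=x+\delta p$. Then $\|z-x\|=\delta$ and, as $t\to0^+$,
\[
\|S_tz-x\|\geq\varepsilon(S_tz-x)_i(\xi)
=\delta-\varepsilon t\,w(s)\big(V_n(z(\xi)+c(s))\big)_i+o(t).
\]
We insert this in (\ref{e.Benilan}), divide by $t$ and let $t\to0^+$. By
the upper semicontinuity of the bracket, we obtain
\[
-\varepsilon w(s)\big(V_n(z(\xi)+c(s))\big)_i
\leq-\varepsilon v_i(\xi)+\omega\delta.
\]
Now let $\delta\to0^+$. As $V_n$ is continuous, and as $\varepsilon$ and
$i$ are arbitrary, (\ref{e.forced}) follows.

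Put $\gamma_n(s)=v(n,s)/w(s)$ for $n\in\overline{\N}$ and $|s|<1$. By
(\ref{e.forced}), the point $\gamma_n(s)$ lies on the compact curve
\[
\Gamma_1=\{(r,-r):|r|\leq1\}\quad\mbox{or}\quad
\Gamma_2=\{(r,-r^3):|r|\leq1\},
\]
according as $n\in\N$ is odd or even. Since $v$ is continuous,
$\gamma_n(s)\to\gamma_\infty(s)$ as $n\to\infty$. Therefore
\[
\gamma_\infty(s)\in\Gamma_1\cap\Gamma_2=\{(-1,1),(0,0),(1,-1)\}.
\]
The mapping $\gamma_\infty$ is continuous on the interval $(-1,1)$, so it
is constant.

On the other hand, let $b_n(s)=x_1(n,s)+s-x_2(n,s)$. We have
$b_\infty(\pm1)=\pm1$. If $s<1$ is close to $1$, then $b_\infty(s)>0$.
Thus $nb_n(s)\geq1$ for large $n$, and (\ref{e.forced}) gives
$\gamma_\infty(s)=(1,-1)$. In the same way, $\gamma_\infty(s)=(-1,1)$ if
$s>-1$ is close to $-1$. This is a contradiction.

Finally, an operator which generates $\{S_t\}$ is nonempty. So the last
assertion follows from Lemma \ref{l.Benilan}.
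\end{proof}

\begin{remark}
(i) If the orbit of some $x\in X$ had a right derivative $-v$ at $t=0$,
then (\ref{e.forced}) would hold, which we have seen to be impossible.
So the generator of $\{S_t\}$, in the sense of Definition
\ref{d.semigroup}, has empty domain. In particular, the condition
(\ref{e.smooth}) in Theorem \ref{t.local} cannot be replaced by
Lipschitz continuity in $(t,x)$.

(ii) The space in Theorem \ref{t.example} is not reflexive, and all the
orbits of $\{S_t\}$ are Lipschitz continuous. We do not decide whether
Question \ref{q.nonexp} has a positive answer in every reflexive space,
or whether every nonexpansive semigroup on a closed convex set has a
Lipschitz continuous orbit.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ab}
Abate, M.:
The infinitesimal generators of semigroups of holomorphic maps.
Ann. Mat. Pura Appl. 161, 167--180 (1992)

\bibitem{AN}
Arendt, W., Nikolski, N.:
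Vector-valued holomorphic functions revisited.
Math. Z. 234, 777--805 (2000)

\bibitem{Ba}
Baillon, J.-B.:
G\'en\'erateurs et semi-groupes dans les espaces de Banach
uniform\'ement lisses.
J. Funct. Anal. 29, 199--213 (1978)

\bibitem{Bar}
Barbu, V.:
``Nonlinear Differential Equations of Monotone Types in Banach Spaces",
Springer, New York (2010)

\bibitem{Be}
B\'enilan, Ph.:
\'Equations d'\'evolution dans un espace de Banach quelconque et
applications. Th\`ese, Orsay (1972)

\bibitem{BP}
Berkson, E., Porta, H.:
Semigroups of analytic functions and composition operators.
Michigan Math. J. 25, 101--115 (1978)

\bibitem{CM}
Chernoff, P.R., Marsden, J.E.:
``Properties of Infinite Dimensional Hamiltonian Systems",
Lecture Notes in Math. 425, Springer, Berlin (1974)

\bibitem{Cr}
Crandall, M.G.:
Nonlinear semigroups and evolution governed by accretive operators.
In: Proc. Sympos. Pure Math. 45, Part 1, pp. 305--337.
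Amer. Math. Soc., Providence, RI (1986)

\bibitem{CL1}
Crandall, M.G., Liggett, T.M.:
Generation of semi-groups of nonlinear transformations on general
Banach spaces.
Amer. J. Math. 93, 265--298 (1971)

\bibitem{CL2}
Crandall, M.G., Liggett, T.M.:
A theorem and a counterexample in the theory of semigroups of nonlinear
transformations.
Trans. Amer. Math. Soc. 160, 263--278 (1971)

\bibitem{CP}
Crandall, M.G., Pazy, A.:
Semi-groups of nonlinear contractions and dissipative sets.
J. Funct. Anal. 3, 376--418 (1969)

\bibitem{EH}
Earle, C.J., Hamilton, R.S.:
A fixed point theorem for holomorphic mappings.
In: Proc. Sympos. Pure Math. 16, pp. 61--65.
Amer. Math. Soc., Providence, RI (1970)

\bibitem{FPS}
Flato, M., Pinczon, G., Simon, J.:
Non linear representations of Lie groups.
Ann. Sci. \'Ecole Norm. Sup. (4) 10, 405--418 (1977)

\bibitem{FV}
Franzoni, T., Vesentini, E.:
``Holomorphic Maps and Invariant Distances",
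North-Holland, Amsterdam (1980)

\bibitem{GHKK}
Graham, I., Hamada, H., Kohr, G., Kohr, M.:
Loewner PDE in infinite dimensions.
arXiv preprint (2023)

\bibitem{HK}
Hamada, H., Kohr, G.:
Loewner chains and the Loewner differential equation in reflexive
complex Banach spaces.
Rev. Roumaine Math. Pures Appl. 49, 247--264 (2004)

\bibitem{Ha}
Harris, L.A.:
Schwarz--Pick systems of pseudometrics for domains in normed linear
spaces.
In: ``Advances in Holomorphy", pp. 345--406.
North-Holland, Amsterdam (1979)

\bibitem{Ki}
Kisy\'nski, J.:
A proof of the Trotter--Kato theorem on approximation of semi-groups.
Colloq. Math. 18, 181--184 (1967)

\bibitem{Ko}
K\=omura, Y.:
Differentiability of nonlinear semigroups.
J. Math. Soc. Japan 21, 375--402 (1969)

\bibitem{Re}
Reich, S.:
A nonlinear Hille--Yosida theorem in Banach spaces.
J. Math. Anal. Appl. 84, 1--5 (1981)

\bibitem{RS96}
Reich, S., Shoikhet, D.:
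Generation theory for semigroups of holomorphic mappings in Banach
spaces.
Abstr. Appl. Anal. 1, 1--44 (1996)

\bibitem{RS98}
Reich, S., Shoikhet, D.:
Metric domains, holomorphic mappings and nonlinear semigroups.
Abstr. Appl. Anal. 3, 203--228 (1998)

\bibitem{RS05}
Reich, S., Shoikhet, D.:
``Nonlinear Semigroups, Fixed Points, and Geometry of Domains in Banach
Spaces",
Imperial College Press, London (2005)

\bibitem{St}
Stach\'o, L.L.:
On the structure of $C_0$-semigroups of holomorphic Carath\'eodory
isometries in Hilbert space.
J. Math. Anal. Appl. 445, 139--150 (2017)

\bibitem{Ve}
Vesentini, E.:
Semigroups of holomorphic isometries.
Adv. Math. 65, 272--306 (1987)

\end{thebibliography}

\end{document}
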